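\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[left=2.7cm,right=2.7cm,top=3cm,bottom=3cm]{geometry}
\usepackage{hyperref}

\newtheorem{main}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\numberwithin{equation}{section}

\def\R{\mathbb R}
\def\M{\mathcal M}
\def\HH{\mathcal H^m}
\def\CC{\mathcal C}
\def\e{\varepsilon}
\def\p{\partial}
\def\one{\mathbf 1}
\def\err{\mathfrak e}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Hess}{Hess}

\title[Gel'fand's inverse problem below Lipschitz regularity]{Gel'fand's inverse interior spectral problem\\ below Lipschitz regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the eigenvalues of $-\Delta_g+q$ and the restrictions of its eigenfunctions to an open set determine a closed $n$-manifold $(M,g)$ and a bounded potential $q$, provided that $g\in H^s$ for some $s>n/2$. This is the whole range in which $H^s$ metrics are continuous, one derivative below the range in which they are Lipschitz. The determination is stable with a double-logarithmic modulus. In particular, the problem is quantitatively stable under bounds on the diameter, the injectivity radius and the $L^p$-norm of the Ricci curvature, for $p>\max\{n/2,n-2\}$. The case $p=\infty$ answers a question of J.~Lu. The main ingredient is an extension of Tataru's unique continuation theorem for waves to these non-Lipschitz metrics.
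\end{abstract}

\maketitle

\section{Introduction}

In 1954 Gel'fand \cite{Ge} asked whether a Schr\"odinger operator can be recovered from spectral information collected on the boundary of a domain. For potentials on Euclidean domains this was settled in \cite{NSU,No}. When the manifold and its metric are also unknown, the solution comes from the Boundary Control method \cite{B87,BK}, whose analytic input is Tataru's unique continuation theorem for waves \cite{T95}; see \cite{KKL}. We work with the version for closed manifolds \cite{KrKL,BKL}, in which the eigenfunctions are observed on an arbitrary open set.

How regular must the metric be? The question is tied to stability, because a compact class of manifolds is stable exactly when uniqueness holds for all its members, including the non-smooth limits. Uniqueness for metrics in the Zygmund class $C^2_*$ was proved in \cite{AKKLT}, and gave stability without a rate under bounds on the Ricci curvature and the injectivity radius. Double-logarithmic rates were found in \cite{BKL,BILL} under bounds on the curvature tensor and some of its derivatives. Lu \cite{Lu} obtained such a rate for the metric and the potential together, and asked whether it survives when only the Ricci curvature, the diameter and the injectivity radius are controlled. Honda and Lu \cite{HL} then proved uniqueness for RCD spaces whose regular set carries a Lipschitz metric. They deduced stability, again without a rate, for non-collapsed manifolds of bounded Ricci curvature.

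Lipschitz continuity is the customary limit of this theory. It suffices for elliptic unique continuation \cite{AKS}, while H\"older continuity of any order less than one does not \cite{Pl,Mi,Man}. (Scalar elliptic coefficients behave better, see \cite{SC}.) On the Sobolev scale, Lipschitz continuity requires $g\in H^s$ with $s>n/2+1$. This excludes the $H^s$ metrics, $s>n/2$, used as rough initial data in general relativity \cite{Max}, and the three-manifolds with curvature in $L^2$ that appear in \cite{KRS}. We show that the extra derivative is not needed.

\medskip
Let $(M,g)$ be a connected closed manifold of dimension $n\geq2$ with a continuous metric, and let $q\in L^\infty(M)$ be real. The operator $-\Delta_g+q$, defined by its quadratic form, has eigenvalues $\lambda_1<\lambda_2\leq\cdots$ and a real orthonormal basis of eigenfunctions $\phi_j$.

\begin{definition}\label{def-data}
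Let $U_i\subset M_i$, $i=1,2$, be nonempty open sets and let $\iota:U_1\to U_2$ be a Riemannian isometry. The spectral data of $-\Delta_{g_i}+q_i$ on $U_i$ are \emph{$\delta$-close} if the eigenbases can be chosen so that
$$|\lambda_j^1-\lambda_j^2|+\|\phi_j^1-\phi_j^2\circ\iota\|_{L^2(U_1)}\leq\delta\quad\text{for all }j\leq\delta^{-1}.$$
They \emph{coincide} if the left-hand side can be made zero for all $j$.
\end{definition}

\begin{main}\label{thm-unique}
For $i=1,2$, let $M_i$ be a connected closed smooth $n$-manifold with a Riemannian metric $g_i$ of class $H^s$, $s>n/2$, and let $q_i\in L^\infty(M_i)$. If the spectral data coincide on nonempty open sets, then there is an isometry $F:(M_1,g_1)\to(M_2,g_2)$ with $q_1=q_2\circ F$.
\end{main}

Given any $\gamma>0$, the theorem admits metrics that are not $C^{0,\gamma}$ on any open set of a chart. For $s\leq n/2$, an $H^s$ metric need not be continuous.

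What we use about $H^s$ is that the set where the difference quotients are large is less than two-dimensional. Fix $m\in(1,2)$. The Hausdorff content $\HH(E)$ of $E\subset\R^n$ is the infimum of $\sum\ell_Q^m$ over countable covers of $E$ by dyadic cubes $Q$ of side $\ell_Q$. For a scalar or matrix function $f$ on a ball $B$, put
\begin{equation}\label{seminorm}
\Lip f(x)=\sup_{y\in B\setminus\{x\}}\frac{|f(y)-f(x)|}{|y-x|},\qquad
[f]_B=\sup_{\lambda>0}\,\lambda\,\HH\big(\{\Lip f>\lambda\}\big)^{1/2}.
\end{equation}

\begin{definition}\label{def-class}
For $\Lambda\geq1$, let $\M(n,m,\Lambda)$ be the class of connected closed $C^1$ manifolds of dimension $n$ with a continuous metric $g$ of diameter at most $\Lambda$, such that every point is the centre of a chart on the Euclidean ball $B$ of radius $\Lambda^{-1}$ in which $\Lambda^{-1}I\leq g\leq\Lambda I$ and $[g]_B\leq\Lambda$.
\end{definition}

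These classes contain all Lipschitz metrics. By Lemma \ref{lem-sobolev} they also contain all $W^{s,p}$ metrics with
\begin{equation}\label{range}
1<p<\infty,\qquad s>\max\Big\{\frac np,\;1+\frac{n-2}p\Big\}.
\end{equation}
Theorem \ref{thm-unique} holds throughout $\M(n,m,\Lambda)$, and has the following quantitative form.

\begin{main}\label{thm-stable}
There are $C,\delta_0>0$ depending on $n,m,\Lambda$, and $c>0$ depending only on $n,m$, with the following property. Let $(M_i,g_i)\in\M(n,m,\Lambda)$ and $\|q_i\|_{L^\infty}\leq\Lambda$, and let $U_1$ contain a ball of radius $\Lambda^{-1}$. If the spectral data on $U_i$ are $\delta$-close and $\delta<\delta_0$, then there is a $C^1$ diffeomorphism $F:M_1\to M_2$ such that
$$e^{-\omega(\delta)}g_1\leq F^*g_2\leq e^{\omega(\delta)}g_1,\qquad \omega(\delta)=C\big(\log|\log\delta|\big)^{-c}.$$
If moreover $\|q_i\|_{C^{0,1}}\leq\Lambda$, then $\|q_1-q_2\circ F\|_{L^\infty}\leq\omega(\delta)$.
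\end{main}

In particular the Lipschitz distance between the manifolds is at most $\omega(\delta)$. Through harmonic coordinates, the theorem applies to integral curvature bounds.

\begin{main}\label{thm-curv}
Let $\max\{n/2,n-2\}<p\leq\infty$. Consider connected closed smooth Riemannian $n$-manifolds of diameter at most $D$ that satisfy one of the conditions
\begin{itemize}
\item[(a)] $\|{\rm Ric}\|_{L^p}\leq K$ and ${\rm inj}\geq r_0$;
\item[(b)] $\|{\rm Rm}\|_{L^p}\leq K$ and ${\rm vol}\,B(x,r)\geq v_0r^n$ for all $x$ and all $r\leq r_0$.
\end{itemize}
Let $\|q_i\|_{C^{0,1}}\leq K$ and let $U_1$ contain a ball of radius $r_0$. Then both conclusions of Theorem \ref{thm-stable} hold, with $C,\delta_0$ depending on $n,p,D,K,r_0,v_0$, and $c$ depending only on $n,p$.
\end{main}

Case (a) with $p=\infty$ answers the question in \cite{Lu}. For $n\leq4$ the theorem covers every $p>n/2$, the full subcritical range of convergence theory under integral curvature bounds.

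These results rest on the following extension of Tataru's theorem.

\begin{main}\label{thm-uc}
Let $P=\rho(x)\p_t^2-\dv(a(x)\nabla)+q(x)$ on $\R\times B$ have real coefficients, with $\rho>0$, $a$ symmetric and positive definite, and $q\in L^\infty$. Suppose that $[\rho]_B+[a]_B<\infty$ for some $m\in(1,2)$; for instance, $\rho,a\in H^s$ with $s>n/2$. If an $H^1$ solution of $Pw=0$ vanishes on one side of a timelike $C^2$ hypersurface near a point of it, then $w=0$ near that point.
\end{main}

We describe the proofs. A Carleman weight must be convex enough to dominate the derivatives of the metric, which here are unbounded near a dense set. However, once the time frequency has been localized by Tataru's Gaussian multiplier, only the traces of the Hessian on certain two-planes matter. The function $|x|^{2-m}$ has positive trace on every two-plane when $m<2$, a fact familiar from the potential theory of Harvey and Lawson \cite{HaL}. We add one such function to the weight for each cube in an optimal cover of the sets $\{\Lip g>\lambda\}$. The sum has a small gradient and supplies the missing convexity (Section \ref{sec-carleman}). Weights adapted to rough lower order terms were used by Koch and Tataru \cite{KT}. In Section \ref{sec-uc} we iterate a local low-frequency estimate, in the spirit of \cite{BKL16,LL}, and keep track of its degeneration at the light cone as in \cite{BILL,FO}.

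The second difficulty is geometric. Geodesics of our metrics may branch, so we cannot rely on the distance functions to $U$ to separate points. We use a form of the Boundary Control method that follows the support of the unitary map $\phi_j^1\mapsto\phi_j^2$. Distance coordinates are needed only at short range (Section \ref{sec-coordinate}). A bounded number of steps shows that the support is close to the graph of an almost isometry (Section \ref{sec-metric}), and the potential is then recovered in Section \ref{sec-potential}.

We do not claim that the modulus $\omega$ is optimal. The problem for general RCD spaces, posed in \cite{HL}, is not addressed. Our method also leaves the following open.

\smallskip
{\bf Question.} \emph{Does Theorem \ref{thm-curv} hold when $n\geq5$ and $n/2<p\leq n-2$?}

\section{Preliminaries}\label{sec-prelim}

Throughout,
$$\alpha=1-m/2\in(0,1/2).$$
Exponents, such as $C$ in $\e^{C}$ and $c$ in $\e^c$, depend only on $n,m$. Other constants attached to manifolds in $\M(n,m,\Lambda)$ may also depend on $\Lambda$. Unmarked norms are $L^2$ norms or operator norms on $L^2$.

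The content $\HH$ is comparable to the one defined with balls, and a ball of radius $r$ has content comparable to $r^m$. So $[f]$ changes by bounded factors under rigid motions, fixed linear changes of variables, and composition with a fixed Lipschitz function. It does not increase under restriction.

\begin{lemma}\label{lem-holder}
With $C=C(n,m)$, we have $|f(x)-f(y)|\leq C[f]_B|x-y|^\alpha$ and $[f(r\,\cdot)]_{B/r}\leq Cr^\alpha[f]_B$.
\end{lemma}

\begin{proof}
If $|f(x)-f(y)|=\lambda|x-y|$, then $\Lip f\geq\lambda/4$ on $B\cap B(x,|x-y|)$. Hence $\lambda^2|x-y|^m\leq C[f]_B^2$. For the second claim, the dilation multiplies $\Lip f$ by $r$ and contents by at most $Cr^{-m}$.
\end{proof}

The next lemma is a variant of the classical estimates for exceptional sets of Sobolev functions \cite{AH}.

\begin{lemma}\label{lem-sobolev}
If $(s,p)$ satisfies \eqref{range}, there is $m\in(1,2)$ such that $[f]_B\leq C(n,s,p,B)\|f\|_{W^{s,p}(\R^n)}$ for every ball $B$.
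\end{lemma}

\begin{proof}
If $p<2$, then $W^{s,p}\subset H^{s'}$ for some $s'>n/2$. So assume $p\geq2$ and $\|f\|_{W^{s,p}}=1$. Choose $m\in(1,2)$ and $\vartheta>0$ with $m>n-(s-1)p+p\vartheta$. Let $f=\sum_{j\geq0}f_j$ be a Littlewood--Paley decomposition. For a dyadic cube $Q$ of side $2^{-j}$, put $t_Q=\sup_Q(|f_j|+2^{-j}|\nabla f_j|)$. The Sobolev inequality on $Q$ and Bernstein's inequality give $\sum_Qt_Q^p\leq C2^{j(n-sp)}$.

Given $\lambda>0$, let $\mu_j=2^{-j\vartheta}\lambda$. Let $E$ be the union, over all $j$ and all $Q$ of side $2^{-j}$ with $t_Q\geq2^{-j}\mu_j$, of the $(t_Q/\mu_j)$-neighbourhoods of $Q$. Since $m<p$,
$$\HH(E)\leq C\sum_j2^{j(p-m)}\sum_Q(t_Q/\mu_j)^p\leq C\lambda^{-p}.$$
If $x\notin E$, then $t_Q\leq\mu_j(2^{-j}+{\rm dist}(x,Q))$ for every $Q$ of side $2^{-j}$. Use the bound on $\nabla f_j$ when $|x-y|\leq2^{-j}$ and the bound on $f_j$ otherwise. This gives $|f_j(x)-f_j(y)|\leq C\mu_j|x-y|$, so $\Lip f(x)\leq C\lambda$. Thus $\HH(\{x\in B:\Lip f>\lambda\})\leq C\min\{1,\lambda^{-p}\}\leq C\lambda^{-2}$.
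\end{proof}

Let $(M,g)\in\M(n,m,\Lambda)$ and $H=-\Delta_g+q$. Adding one constant to all potentials, we assume $1\leq q\leq3\Lambda$. We record some standard facts.

\smallskip
\noindent(P1) After a linear change, the chart centred at a point has $g(0)=I$. We call such a chart \emph{normalized}. By Lemma \ref{lem-holder}, on a small ball of radius $r$ about the centre, distances and volumes are Euclidean up to a factor $1+O(r^\alpha)$.

\smallskip
\noindent(P2) Near their centres, transition maps between normalized charts are bounded in $C^{1,\alpha}$. Indeed, harmonic coordinates exist on balls of a uniform size, and they are bounded in $C^{1,\alpha}$ in each chart by the Schauder estimates \cite[Sec.~8.11]{GT}.

\smallskip
\noindent(P3) The local Poincar\'e inequality gives $\lambda_j\geq cj^{2/n}$. Since $\lambda_1\leq3\Lambda$, the Harnack and Schauder estimates give $|\phi_1|\geq c$ and $\|\phi_1\|_{C^{0,1}}\leq C$.

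\smallskip
\noindent(P4) The operator $\cos(t\sqrt H)$ enlarges supports by at most $|t|$, and
\begin{equation}\label{DG}
\|\one_Xe^{-\sigma H}\one_Y\|\leq e^{-d(X,Y)^2/4\sigma},
\end{equation}
see \cite{Si}. Let $G_\sigma=e^{\sigma\p_t^2}$ be convolution in $t$ with $(4\pi\sigma)^{-1/2}e^{-t^2/4\sigma}$. If $w=\cos(t\sqrt H)f$, then $G_\sigma w=e^{-\sigma H}w$.

\section{A Carleman estimate}\label{sec-carleman}

Fix $\kappa\in(0,1/10]$ and $b\in\R$ with $\kappa_b:=1-b^2\geq\kappa$. Thus $\kappa$ measures how far the hyperplane $x_1+bt=0$ is from being characteristic. We use parameters
$$\eta=\kappa^{N_1},\qquad\tau\geq\kappa^{-N_2},\qquad r=\tau^{-1+\alpha/8},$$
where first $N_1$ and then $N_2$ are chosen large, depending only on $n,m$. In particular we require $\tau^{-\alpha/8}\leq\eta^2$, that is, $r^{-1}\leq\eta^2\tau$. Here and in Section \ref{sec-local}, $X\lesssim Y$ means $X\leq\kappa^{-C}Y$, with $C=C(n,m)$ independent of $N_1,N_2$.

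We assume that the coefficients of $P$ satisfy
\begin{equation}\label{small}
|a-I|+|\rho-1|+[a]_{B_1}+[\rho]_{B_1}\leq\eta^7,\qquad|q|\leq1,
\end{equation}
on the unit ball $B_1\subset\R^n$. For $|x|<1/2$, let $\osc(x)$ be the oscillation of the pair $(a,\rho)$ on $B(x,r)$. The smooth part of the weight is
\begin{equation}\label{phi0}
\varphi_0(t,x)=h_0(x)-bt-\frac\gamma2t^2,\qquad h_0(x)=-x_1+\Gamma x_1^2-2|x|^2,
\end{equation}
with $\Gamma=5/\kappa$ and $\gamma=2\Gamma b^2+4$. The symbol $\p$ denotes Euclidean derivatives in $x=(x_1,x')$.

\subsection{The weight}

\begin{lemma}\label{lem-weight}
There are smooth functions $\psi$, $\Theta$ and $A\geq1$ on $B_{1/2}$ such that, with $h=h_0+\psi$,
\begin{gather}
|\psi|+|\p\psi|\leq\eta^5,\qquad\osc\lesssim\eta rA,\qquad A\lesssim r^{-1},\label{w1}\\
|\p^2h|+|\Theta|\lesssim A,\qquad|\p^3h|+|\p\Theta|+|\p A|\lesssim r^{-1}A.\label{w2}
\end{gather}
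Moreover, for all $\xi=(\xi_1,\xi')\in\R^n$ and $Y\geq0$, writing $X=|\xi'|^2/\kappa_b$,
\begin{equation}\label{w3}
\p^2h(\xi,\xi)+(\p_1^2h-\gamma b^2)Y\geq\frac\alpha2A\,(X+Y)+\Theta\,(X-Y)-C(m)A\,\xi_1^2.
\end{equation}
\end{lemma}

\begin{proof}
Let $\ell_0\in[r,2r)$ be a power of $2$. For $\lambda=1,2,4,\dots$, let $E_\lambda$ be the union of the dyadic cubes of side $\ell_0$ that contain a point $x\in B_{1/2}$ with $\osc(x)>\eta\lambda r$. Only finitely many $E_\lambda$ are nonempty. On $E_\lambda$ we have $\Lip a+\Lip\rho\geq c(n)\eta\lambda$, so \eqref{small} gives
$$\HH(E_\lambda)\leq C\eta^{12}\lambda^{-2}.$$
Since $m<n$, covering a cube of side $\ell_0$ by smaller cubes costs at least $\ell_0^m$. Hence $\HH(E_\lambda)$ is attained by a finite disjoint family $\mathcal Q_\lambda$ of cubes of side at least $\ell_0$. By minimality, for every dyadic cube $Q'$,
\begin{equation}\label{packing}
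\sum_{Q\in\mathcal Q_\lambda,\;Q\subset Q'}\ell_Q^m\leq\ell_{Q'}^m.
\end{equation}

Write $\hat x=(x_1,x'/\sqrt{\kappa_b})$. For a cube with centre $x_Q$, put $R_Q(x)=(\ell_Q^2+|\hat x-\hat x_Q|^2)^{1/2}$. Define
$$\psi=\sum_\lambda\sum_{Q\in\mathcal Q_\lambda}\lambda\ell_Q^m\,\frac{R_Q^{2-m}-R_Q(0)^{2-m}}{2-m},\qquad
A=1+\sum_\lambda\sum_{Q\in\mathcal Q_\lambda}\lambda\ell_Q^mR_Q^{-m}.$$
We have $\lambda\lesssim A$ on $E_\lambda$, and therefore $\osc\lesssim\eta rA$.

For fixed $x$, the cubes with $2^j\leq\ell_Q+|x-x_Q|<2^{j+1}$ lie in boundedly many dyadic cubes of side $2^{j+1}$. By \eqref{packing} and $m>1$,
$$\sum_{Q\in\mathcal Q_\lambda}\ell_Q^mR_Q^{1-m}\leq C\sum_{j\in\mathbb Z}2^{j(1-m)}\min\{2^{jm},\HH(E_\lambda)\}\leq C\,\HH(E_\lambda)^{1/m}.$$
Since $m<2$, it follows that
$$\sum_\lambda\sum_Q\lambda\ell_Q^mR_Q^{1-m}\leq C\eta^{12/m}\sum_\lambda\lambda^{1-2/m}\leq C\eta^6.$$
This gives $|\p\psi|\lesssim\eta^6$ and, as $R_Q\geq r$, also $A\lesssim r^{-1}$. So \eqref{w1} holds.

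We turn to \eqref{w3}. Since $\p_1^2h_0-\gamma b^2=2\Gamma(1-b^4)-8+4\kappa_b\geq2+4\kappa_b$, we have
$$\p^2h_0(\xi,\xi)+(\p_1^2h_0-\gamma b^2)Y\geq-4\kappa_bX+(2+4\kappa_b)Y=(X+Y)-(1+4\kappa_b)(X-Y).$$
For a single cube let $\nu=(\hat x-\hat x_Q)/R_Q$, so that $|\nu|\leq1$. The function $R_Q^{2-m}/(2-m)$ contributes to the left side of \eqref{w3} the quantity $R_Q^{-m}$ times
\begin{align*}
|\hat\xi|^2+Y-m(\nu\cdot\hat\xi)^2-m\nu_1^2Y
&\geq X+Y-(2-\alpha)\big(|\nu'|^2X+\nu_1^2Y\big)-C\xi_1^2\\
&\geq\frac\alpha2(X+Y)+\theta_Q\,(X-Y)-C\xi_1^2,
\end{align*}
where $\theta_Q=(1-\alpha/2)(\nu_1^2-|\nu'|^2)$. The first inequality uses $m=2-2\alpha<2-\alpha$. Summing gives \eqref{w3} with
$$\Theta=-(1+4\kappa_b)+\sum_\lambda\sum_Q\lambda\ell_Q^mR_Q^{-m}\theta_Q.$$
Finally, \eqref{w2} follows by differentiating term by term: each derivative costs a factor $\lesssim R_Q^{-1}\leq r^{-1}$.
\end{proof}

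\subsection{The estimate}

Let $\jmath_r$ be a standard mollifier supported in $B(0,r)$. Until the end of Section \ref{sec-local}, $g$ denotes the smooth metric with $g^{-1}=(a/\rho)*\jmath_r$. By \eqref{w1},
\begin{equation}\label{gr}
|g^{-1}-a/\rho|\lesssim\osc,\qquad|\p g|\lesssim r^{-1}\osc\lesssim\eta A,\qquad|\p^2g|\lesssim r^{-1}A.
\end{equation}
Let $1\leq\mu\leq1+\eta$, and put
$$\beta=b+\gamma t,\qquad Z=\mu\p_t+\tau\beta,\qquad\mathcal L=e^{\tau h}\Delta_ge^{-\tau h}-Z^2.$$

\begin{lemma}\label{lem-carleman}
Let $V(t,x)$ be a real Schwartz function supported in $|x|\leq\eta$. Set
$$I=\int A\big(|\p V|^2+\tau^2V^2\big),\qquad J=\int A\big(V_t^2+t^2V_t^2+\tau^2t^2V^2\big).$$
Then $\tau I\lesssim\|\mathcal LV\|^2+\tau\eta^{-1}J$.
\end{lemma}

\begin{proof}
We integrate against $dt\,d{\rm vol}_g$, which is comparable to Lebesgue measure, and $\nabla,\Delta,\Hess$ refer to $g$. Split $\mathcal L=S+T$ into its symmetric and antisymmetric parts:
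\begin{align*}
S&=\big(\Delta+\tau^2|\nabla h|^2\big)-\big(\mu^2\p_t^2+\tau^2\beta^2\big),\\
T&=-\tau\big(2\nabla h\cdot\nabla+\Delta h\big)-\mu\tau\big(2\beta\p_t+\gamma\big).
\end{align*}
Operators in $x$ commute with operators in $t$, so the mixed terms in $\langle SV,TV\rangle$ vanish. Integrating the other terms by parts,
\begin{equation}\label{identity}
\|\mathcal LV\|^2=\|SV\|^2+\|TV\|^2+4\tau\mathcal B,
\end{equation}
where
$$\mathcal B=\int\Hess h(\nabla V,\nabla V)+\tau^2\Hess h(\nabla h,\nabla h)V^2+\tfrac12V\,\nabla\Delta h\cdot\nabla V-\mu\gamma\big(\mu^2V_t^2+\tau^2\beta^2V^2\big).$$

By \eqref{w1}, \eqref{w2} and \eqref{gr}, for $|x|\leq\eta$ we have
\begin{gather*}
|g-{\rm Id}|+|\nabla h+e_1|\lesssim\eta,\qquad|\Hess h-\p^2h|\lesssim\eta A,\\
|\Delta h|\lesssim A\lesssim\eta^2\tau,\qquad|\nabla\Delta h|+|\nabla\Theta|\lesssim\eta^2\tau A.
\end{gather*}
Also $|\beta^2-b^2|\lesssim\eta+\eta^{-1}t^2$. Let $I_1=\int A(\p_1V)^2$. Applying \eqref{w3} with $\xi=\p V$ and $Y=\tau^2V^2$ gives
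\begin{equation}\label{c1}
\frac\alpha2I-\mathcal B\lesssim\Big|\int\Theta\big(|\p'V|^2-\kappa_b\tau^2V^2\big)\Big|+I_1+\eta I+\eta^{-1}J.
\end{equation}

The first term on the right is controlled by $S$. Indeed,
$$-\langle SV,\Theta V\rangle=\int\Theta\big(|\nabla V|^2-\tau^2(|\nabla h|^2-\beta^2)V^2-\mu^2V_t^2\big)+V\,\nabla\Theta\cdot\nabla V,$$
and $\|\Theta V\|^2\lesssim\eta^2\tau^{-1}I$. Hence
\begin{equation}\label{c2}
\Big|\int\Theta\big(|\p'V|^2-\kappa_b\tau^2V^2\big)\Big|\lesssim\eta\tau^{-1}\|SV\|^2+I_1+\eta I+\eta^{-1}J.
\end{equation}
The term $I_1$ is controlled by $T$. The formula for $T$ gives
$$|\p_1V|\lesssim\tau^{-1}|TV|+\eta\big(|\p V|+\tau|V|\big)+|V_t|+|tV_t|,$$
and so
\begin{equation}\label{c3}
I_1\lesssim\eta^2\tau^{-1}\|TV\|^2+\eta^2I+J.
\end{equation}
For $N_1$ large, \eqref{c1}--\eqref{c3} yield
$$\alpha\tau I\leq4\tau\mathcal B+\|SV\|^2+\|TV\|^2+\kappa^{-C}\tau\eta^{-1}J.$$
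The claim follows from \eqref{identity}.
\end{proof}

\section{Quantitative unique continuation}\label{sec-uc}

\subsection{A local estimate}\label{sec-local}

Write $z=(t,x)$, let $\mathbb B$ be the unit ball of $\R^{1+n}$, and put
$$D_b=\{z:x_1+bt+|z|^2<0\}.$$
This is a ball of radius less than $1/\sqrt2$, with outward normal along $(b,e_1)$ at the origin. Fix $\chi\in C_c^\infty(\{|z|<\eta^2\})$ with $0\leq\chi\leq1$, equal to $1$ for $|z|\leq\eta^2/2$, whose derivatives of order $k\leq2$ are bounded by $C\eta^{-2k}$.

\begin{proposition}\label{prop-local}
Assume \eqref{small}, and let $\tau_0\geq\kappa^{-N_2}$ and $\sigma=\eta^2/\tau_0$. If $w$ is a real solution of $Pw=0$ in $\mathbb B$ with
$$\|w\|_{H^1(\mathbb B)}\leq1,\qquad\|w\|_{H^1(\mathbb B\cap D_b)}\leq e^{-2\tau_0},$$
then $\|G_\sigma(\chi w)\|_{L^2(|z|<\eta^5)}\leq e^{-\eta^9\tau_0}$.
\end{proposition}

\begin{proof}
Let $\tau\in[\tau_0,2\tau_0]$, and take $\psi,h,A$ from Lemma \ref{lem-weight}. We write $\err$ for any quantity bounded by $\tau^Ce^{-\eta^4\tau_0/10}$.

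\smallskip
\emph{Step 1: conjugation.} The function $u=\chi w$ satisfies $Pu=f_0+\dv f_1$, where
$$f_0=\rho(\chi_{tt}w+2\chi_tw_t)-a\p\chi\cdot\p w,\qquad f_1=-w\,a\p\chi$$
are supported in $\eta^2/2\leq|z|\leq\eta^2$. By \eqref{phi0},
$$\varphi_0=-(x_1+bt)\big(1-\Gamma(x_1-bt)\big)-2|z|^2.$$
So for $|z|\leq\eta^2$ we have $|\varphi_0|\leq2(|t|+|x|)$, and
\begin{equation}\label{negative}
\varphi_0\leq-|z|^2/2\quad\text{outside }D_b.
\end{equation}
It follows that $\|e^{\tau(\varphi_0+\psi)}u\|\leq2e^{2\eta^5\tau_0}$ and $\|e^{\tau(\varphi_0+\psi)}f_i\|=\err$.

Let $k(t)=-bt-\gamma t^2/2$, $v=G_\sigma(e^{\tau k}u)$ and $F_i=G_\sigma(e^{\tau k}f_i)$. Since $G_\sigma t=(t+2\sigma\p_t)G_\sigma$,
\begin{equation}\label{eq-v}
\rho Z^2v-\dv(a\p v)+qv=F_0+\dv F_1,
\end{equation}
where $Z$ is formed with $\mu=1+2\sigma\tau\gamma\in[1,1+\eta]$.

We regard these as functions of $x$ with values in $L^2(\R_t)$, whose norm we denote by $|\cdot|$. If $f\in L^2(\R)$ is supported in $[-\eta^2,\eta^2]$ and $j+l\leq2$, then
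\begin{equation}\label{timeloc}
|t^j\p_t^lG_\sigma f|\leq\eta^{j+l}\tau^l|G_\sigma f|+\tau^Ce^{-\eta^4\tau_0/2}|f|.
\end{equation}
To see this, split at $|t|=\eta$ and use the decay of the Gaussian kernel. Then split at frequency $\eta\tau$ and use the decay of its Fourier transform.

\smallskip
\emph{Step 2: mollification.} Let $\|f\|_*^2=\int Ae^{2\tau h}|f|^2dx$. Then $\|F_i\|_*=\err$, and \eqref{timeloc} gives $\|Z^2v\|_*\lesssim\tau^2\|v\|_*+\err$. The logarithmic gradient of $Ae^{2\tau h}$ is $\lesssim\tau$. Testing \eqref{eq-v} with $Ae^{2\tau h}v$ therefore gives
\begin{equation}\label{cacc}
\|\p v\|_*\lesssim\tau\|v\|_*+\err.
\end{equation}
Put $r'=\tau^{-1-\alpha/8}$ and $v_1=v*\jmath_{r'}$, the convolution being in $x$. Let $\overline f(x)$ be the average of $|f|$ over $B(x,r')$. The weight $Ae^{2\tau h}$ varies by a bounded factor on such balls, so $\|\overline f\|_*\lesssim\|f\|_*$ and $\|v-v_1\|_*\lesssim r'\|\p v\|_*$. With \eqref{cacc},
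\begin{equation}\label{vv1}
\|v\|_*\leq2\|v_1\|_*+\err.
\end{equation}

Convolve \eqref{eq-v} with $\jmath_{r'}$ and freeze $\rho,a$ at $x$. The error from the second order term in $x$ is
$$\int\big(a^{ij}(y)-a^{ij}(x)\big)\p_jv(y)\,\p_i\jmath_{r'}(x-y)\,dy,$$
whose norm is $\lesssim\osc\cdot\overline{\p v}/r'$. By \eqref{gr}, replacing $\rho^{-1}a^{ij}\p_i\p_jv_1$ with $\Delta_gv_1$ causes an error of the same size. Hence
$$|(\Delta_g-Z^2)v_1|\lesssim\osc\cdot\big(\overline{Z^2v}+\overline{\p v}/r'\big)+\overline v+\overline{F_0}+\overline{F_1}/r'.$$
Lemma \ref{lem-holder} and \eqref{w1} give $\osc^2\lesssim r^{1+\alpha}A$. Also $r^{1+\alpha}\tau^2/r'^2\leq\tau^{3-\alpha/2}$. So $V=e^{\tau h}v_1$ satisfies
$$\|\mathcal LV\|^2\lesssim\tau^{3-\alpha/2}\|v\|_*^2+\err^2.$$

\smallskip
\emph{Step 3: the Carleman estimate.} Apply Lemma \ref{lem-carleman} to $V$. By \eqref{timeloc}, $J\lesssim\eta^2I+\err^2$, so the term $\tau\eta^{-1}J$ can be absorbed up to $\err^2$. With \eqref{vv1} we get
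$$\tau^3\|v\|_*^2\lesssim\tau^{3-\alpha/2}\|v\|_*^2+\err^2,$$
that is, $\|v\|_*=\err$. Let $u'$ equal $u$ outside $D_b$ and zero in $D_b$. Consider the entire $L^2(\R^{1+n})$-valued function
$$y(\zeta)=G_\sigma(e^{\zeta\varphi_0}u').$$
Since $|\psi|\leq\eta^5$ and $\|u-u'\|\leq e^{-2\tau_0}$, we have shown that
$$\|y(\tau)\|\leq e^{-\eta^4\tau_0/20}\quad\text{for all }\tau\in[\tau_0,2\tau_0].$$

\smallskip
\emph{Step 4: removing the weight.} By \eqref{negative}, the subharmonic function $\log\|y\|$ is nonpositive on the right half-plane. By Hopf's lemma, the harmonic measure of $[1,2]$ in that half-plane is at least a constant times ${\rm Re}\,\zeta$ for $|\zeta|\leq1/2$. Therefore
$$\log\|y(\zeta)\|\leq-a_0\,{\rm Re}\,\zeta\qquad\text{for }{\rm Re}\,\zeta\geq0,\ |\zeta|\leq\tau_0/2,$$
where $a_0$ is a small absolute constant times $\eta^4$.

Let $y_0$ be the restriction of $y$ to $|z|<\eta^5$. For such $z=(t,x)$ and $(t',x)\in{\rm supp}\,u$, we have $|\varphi_0(t',x)|\leq4\eta^5+2|t-t'|$. Young's inequality gives, for all $\zeta$,
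$$\|y_0(\zeta)\|\leq2\exp\big(4\eta^5|\zeta|+4\sigma|\zeta|^2\big).$$
On the circle of radius $\varrho=a_0\tau_0/100$ this is at most $2e^{a_0\varrho/10}$. Use this bound on the left half of the circle and the preceding one on the right half. The sub-mean value inequality gives
$$\log\|y_0(0)\|\leq-\frac{a_0\varrho}\pi+\frac{a_0\varrho}{20}+1\leq-\frac{a_0^2\tau_0}{400}+1.$$
Since $\|G_\sigma u-y(0)\|\leq e^{-2\tau_0}$, the proposition follows.
\end{proof}

\subsection{Propagation along a geodesic}

By (P4), applying $G_\sigma$ to a wave produces another wave. Thus the local estimate can be iterated directly.

\begin{proposition}\label{prop-global}
There are $C_1=C_1(n,m)$ and $C_2,\e_0>0$ depending on $n,m,\Lambda$ with the following property. Let $M\in\M(n,m,\Lambda)$, $0<\e<\e_0$, $E=\exp(\e^{-C_1})$, $N\geq E^3$ and $T\leq\Lambda+1$. Suppose that $f$ is real, $\|Hf\|\leq1$, and
$$\|\cos(t\sqrt H)f\|_{L^2((-T,T)\times B(y,\e))}\leq e^{-N}.$$
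Then, whenever $d(y,y')\leq T-C_2\e$,
$$\|e^{-(E/N)H}f\|_{L^2(B(y',\e))}\leq e^{-N/E^2}.$$
\end{proposition}

\begin{proof}
Take $\kappa=\e$, $\ell=\eta^5/10$ and $\vartheta=\kappa\ell/100$. In a chart, $w=\cos(t\sqrt H)f$ solves an equation $Pw=0$ with $\rho=\sqrt{\det g}$ and $a=\rho g^{-1}$. By Lemma \ref{lem-holder}, we can choose $R=\e^C$ so that the following holds in any normalized chart after space and time are dilated by $R^{-1}$. Condition \eqref{small} is satisfied on every unit ball in $B_{10}$, in any orthonormal coordinates, and each of the Riemannian and Euclidean distances on $B_{10}$ is at most $1+\vartheta$ times the other. Define
$$\CC(x,T)=\big\{(t,x'):d(x,x')^2+(|t|-T)_+^2<R^2\big\}.$$

\emph{Claim.} There is $\theta=\e^C$ such that, if $N\geq\theta^{-2}$ and $\|w\|_{L^2(\CC(x,T))}\leq e^{-N}$, then
$$\|e^{-\sigma H}w\|_{L^2(\CC(x',T'))}\leq e^{-\theta N},\qquad\sigma=8\eta^2R^2/N,$$
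whenever $d(x,x')\leq\ell R$ and $T'=T-(1+4\kappa)\ell R\geq0$.

\smallskip
We work in the dilated chart at $x$. Let $\CC_\varrho$ be the Euclidean $\varrho$-neighbourhood of the segment $\Sigma=[-T/R,T/R]\times\{0\}$. Then $\CC_{1-\vartheta}\subset\CC(x,T)$. The functions $w,\nabla w,w_t,\Delta_gw,w_{tt}$ are bounded in $L^2(M)$, uniformly in $t$. Integrating by parts against a cutoff gives
$$\|w\|_{H^1(\CC_{1-2\vartheta})}\leq\e^{-C}e^{-N/2}.$$
The set $\CC(x',T')$ is covered by $\e^{-C}$ balls $B(z,\kappa\ell/4)$ with centres in it, so it suffices to prove the bound on one such ball. There is $z'=(t',x')$ with $|t'|\leq T'/R$ and $|z-z'|\leq1+\vartheta$. Let $z_*$ be the point of $\Sigma$ nearest to $z$. Then $|z-z_*|\leq1+2\ell$.

If $|z-z_*|\leq1-\kappa\ell$, the ball has distance at least $\kappa\ell/2$ from the complement of $\CC_{1-2\vartheta}$. The bound then follows from (P4) and the decay of the Gaussian kernel.

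Otherwise let $\nu=(\nu_t,\nu_x)=(z-z_*)/|z-z_*|$. We show that $|\nu_t|\leq(1-\kappa)|\nu_x|$. Suppose, say, that $\nu_t>(1-\kappa)|\nu_x|$. Then $\nu_t>3/5$, the point $z_*$ is the upper end of $\Sigma$, and
$$1+\vartheta\geq\nu\cdot(z-z')\geq1-\kappa\ell+\ell\nu_t\Big(1+4\kappa-\frac{1+\vartheta}{1-\kappa}\Big)\geq1+\frac{\kappa\ell}2,$$
a contradiction. So $b=\nu_t/|\nu_x|$ satisfies $1-b^2\geq\kappa$.

Move $z_*+(1-2\vartheta)\nu$ to the origin and rotate $\nu_x$ to the direction $e_1$. Then $D_b\subset\CC_{1-2\vartheta}$ and $B(z,\kappa\ell/4)\subset B(0,\eta^5)$. Apply Proposition \ref{prop-local} to $\e^Cw$ with $\tau_0=N/8$. The contribution of $(1-\chi)w$ is again a Gaussian tail. This proves the claim.

\smallskip
Now let $y''\in B(y',\e)$. Divide a minimizing geodesic from $y$ to $y''$ into $k=\lceil d(y,y'')/\ell R\rceil\leq\e^{-C}$ equal pieces. Apply the claim $k$ times, starting from $\CC(y,T-R)$. There is enough time if $C_2$ is large. Choose $C_1$ so that $k$ and $\theta^{-k-2}$ are at most $E^{1/2}$. We obtain $\sigma'\leq E/N$ such that
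$$\|e^{-\sigma'H}w\|_{L^2((-R/2,R/2)\times B(y'',R/2))}\leq e^{-\theta^kN}.$$
Since $w_t$ is bounded, this implies $\|e^{-\sigma'H}f\|_{L^2(B(y'',R/2))}\leq e^{-N/E}$. By \eqref{DG},
$$\|e^{-(E/N)H}f\|_{L^2(B(y'',R/4))}\leq e^{-N/E}+e^{-R^2N/(64E)}.$$
Covering $B(y',\e)$ by $\e^{-C}$ such balls completes the proof.
\end{proof}

\section{Distance coordinates}\label{sec-coordinate}

At short range, distance functions give bi-Lipschitz coordinates. The proof uses only the H\"older continuity of the metric.

\begin{lemma}\label{lem-coordinate}
There are $r_1\in(0,(100\Lambda)^{-1})$ and $C$ such that, for $M\in\M(n,m,\Lambda)$ and $o,x,x'\in M$ with $d(x,o)\leq4r_1$,
$$d(x,x')\leq C\sup_{z\in B(o,r_1/2)}|d(x,z)-d(x',z)|.$$
\end{lemma}

\begin{proof}
Call the supremum $\Delta$. If $\Delta\geq r_1$, then $d(x,x')\leq2d(x,o)+\Delta\leq9\Delta$. So assume $x,x'\in B(o,5r_1)$ and $x\neq x'$. Dilate the normalized chart at $o$ by $r_1^{-1}$. Then $g(0)=I$, and the $C^{0,\alpha}$ seminorm of $g$ on $B_{50}$ is at most $\vartheta=Cr_1^\alpha$, which we take small. In the rest of the proof, constants depend only on $n,m$.

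Let $v=x'-x$. The function $z\mapsto|x-z|^2-|x'-z|^2$ is affine with gradient $2v$. Its absolute value is therefore at least $|v|/3$ on the ball of radius $1/8$ about one of the points $\pm v/(3|v|)$. Choose $z$ in this ball at distance at least $1/100$ from $x$ and $x'$. Exchanging $x$ and $x'$ if necessary,
$$|x-z|-|x'-z|\geq|v|/40.$$
If $|v|\geq\vartheta^{1/2}$, then $d(x,z)-d(x',z)\geq|v|/40-C\vartheta\geq|v|/80$, as required.

Suppose that $|v|<\vartheta^{1/2}$. The unit vector $u=(z-x)/|z-x|$ satisfies $u\cdot v\geq|v|/40$. Let $\gamma$ be a unit speed minimizing geodesic from $x$ to $z$, and let $u(t)$ be the direction of $\gamma(t)-x$. For $t/2\leq t'\leq t$, the points $x,\gamma(t'),\gamma(t)$ give equality in the triangle inequality for $d$. They give equality up to $C\vartheta t^{1+\alpha}$ for the constant metric $g(x)$. Hence $|u(t)-u(t')|\leq C(\vartheta t^\alpha)^{1/2}$. Summing over dyadic scales, $|u(t)-u|\leq C\vartheta^{1/2}$ for all $t$. With $t=1000|v|$ and $y=\gamma(t)$,
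$$d(x,z)-d(x',z)\geq d(x,y)-d(x',y)\geq u(t)\cdot v-\frac{|v|^2}{2|y-x|}-C\vartheta|v|\geq\frac{|v|}{80}.$$
This proves the lemma.
\end{proof}

\section{Stability of the metric structure}\label{sec-metric}

Assume the hypotheses of Theorem \ref{thm-stable}, with $\delta$ small. Let $U=B(x_0,\Lambda^{-1})\subset U_1$. By lifting paths, $\iota$ maps $U$ onto the ball of the same radius about $\iota(x_0)$, and it preserves distances on $B(x_0,(2\Lambda)^{-1})$. We identify $U$ with its image.

Write $H_i=-\Delta_{g_i}+q_i$ and $L=|\log\delta|$. Let $W:L^2(M_1)\to L^2(M_2)$ be the unitary operator with $W\phi_j^1=\phi_j^2$ for all $j$.

\begin{lemma}\label{lem-W}
For $L^{-1}\leq\sigma\leq1$ and $|t|\leq\Lambda+1$,
\begin{gather}
\big\|\cos(t\sqrt{H_2})e^{-\sigma H_2}W-We^{-\sigma H_1}\cos(t\sqrt{H_1})\big\|\leq\delta^{1/3},\label{W1}\\
\big\|\one_Ue^{-\sigma H_2}W-\one_Ue^{-\sigma H_1}\big\|\leq\delta^{1/3}.\label{W2}
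\end{gather}
The same holds with the manifolds exchanged and $W^*$ in place of $W$.
\end{lemma}

\begin{proof}
On the span of the $\phi_j^1$ with $j>\delta^{-1}$, each term has norm at most $\exp(-c\delta^{-2/n}/L)\leq\delta$, by (P3). On the span of the remaining eigenfunctions, the first operator has norm at most $C\delta$, because $e^{-\sigma\lambda}\cos(t\sqrt\lambda)$ is uniformly Lipschitz in $\lambda\geq0$. The second sends each $\phi_j^1$, $j\leq\delta^{-1}$, to a function of norm at most $2\delta$. Its norm on their span is thus at most $2\delta^{1/2}$.
\end{proof}

\subsection{The approximate support of $W$}

Let $k_*=\lceil2\Lambda/r_1\rceil+1$. Define $\e$ by requiring that $E=\exp(\e^{-C_1})$ satisfy $E^{12k_*}=L$, that is,
\begin{equation}\label{eps}
\e=\big(12k_*/\log|\log\delta|\big)^{1/C_1}.
\end{equation}
For $0\leq k\leq k_*$, put
$$N_k=L^{1/2}E^{-3k},\qquad\sigma_k=L^{-1}+\sum_{j<k}2E/N_j,\qquad K_k=e^{-\sigma_kH_2}W.$$
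Then $N_k\geq L^{1/4}$ and $\sigma_k\leq L^{-1/4}$. Define
$$S_k=\big\{(x,y)\in M_1\times M_2:\ \|\one_{B(y,\e)}K_k\one_{B(x,\e)}\|>e^{-N_k}\big\}.$$
If $(x,y)\in S_k$, we call $x$ and $y$ \emph{$k$-partners}.

\begin{lemma}\label{lem-lift}
The following statements hold, as do those obtained by exchanging $M_1$ and $M_2$.
\begin{itemize}
\item[(1)] Every point of $M_1$ has a $k$-partner.
\item[(2)] If $(x,y)\in S_0$ and $y\in B(x_0,(3\Lambda)^{-1})$, then $d(x,y)\leq3\e$.
\item[(3)] If $(x,y)\in S_{k+1}$ and $y'\in M_2$, then $y'$ has a $k$-partner $x'$ with $d(x,x')\leq d(y,y')+C\e$.
\end{itemize}
\end{lemma}

\begin{proof}
(1) Take $f$ supported in $B(x,\e)$ with $\|f\|=1$ and $\|f\|_{H^1}\leq C/\e$. By \eqref{W1}, $\|K_kf\|\geq1/2$. Since $M_2$ is covered by $C\e^{-n}$ balls of radius $\e$, the norm of $K_kf$ on one of them exceeds $e^{-N_k}$.

(2) If $d(x,y)>3\e$, then \eqref{W2} and \eqref{DG} bound the norm in the definition of $S_0$ by $\delta^{1/3}+e^{-\e^2L/4}\leq e^{-N_0}$.

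(3) Let $T=d(y,y')+C_2\e$, and suppose that $y'$ has no $k$-partner in $B(x,T+2\e)$. Let $f$ be a real function of norm one supported in $B(x,\e)$. For $|t|\leq T$, the function $\cos(t\sqrt{H_1})f$ is supported in $B(x,T+2\e)$. Covering this ball by $\e$-balls and using \eqref{W1},
$$\|\cos(t\sqrt{H_2})K_kf\|_{L^2(B(y',\e))}\leq C\e^{-n}e^{-N_k}+2\delta^{1/3}.$$
Since $\|H_2K_kf\|\leq L$, Proposition \ref{prop-global} applies to $L^{-1}K_kf$ with $N=N_k/2$. It gives
$$\|K_{k+1}f\|_{L^2(B(y,\e))}\leq Le^{-N_k/(2E^2)}\leq e^{-N_{k+1}}.$$
This contradicts $(x,y)\in S_{k+1}$.

Finally, $\|K_k^*-e^{-\sigma_kH_1}W^*\|\leq\delta^{1/3}$. Each estimate above has room for this error, so the exchanged statements follow in the same way.
\end{proof}

\begin{proposition}\label{prop-distortion}
Let $S=S_{k_*}$. For all $(x,y),(z,z')\in S$,
\begin{equation}\label{distortion}
|d(x,z)-d(y,z')|\leq C\e.
\end{equation}
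\end{proposition}

\begin{proof}
Let $R_k=(4\Lambda)^{-1}+kr_1/2$. We prove the following by induction. The constants may grow with $k$, which is bounded.

\smallskip
\noindent$(*_k)$ If $(z,y)\in S_k$ and $z\in B(x_0,R_k)$, then all $k$-partners of $y$ are within $C\e$ of $z$, and all $k$-partners of $z$ are within $C\e$ of $y$.

\smallskip
Lemma \ref{lem-lift}(2) gives $(*_0)$. Assume $(*_k)$ and put $\Omega=B(x_0,R_k-r_1/2)\subset M_1$.

We first show that \eqref{distortion} holds for $(x,y),(z,z')\in S_{k+1}$ with $z\in\Omega$. Apply Lemma \ref{lem-lift}(3) to both pairs. The point $z'$ then has $k$-partners $\tilde x,\tilde z$ with
$$d(x,\tilde x)\leq d(y,z')+C\e,\qquad d(z,\tilde z)\leq C\e.$$
By $(*_k)$, $d(\tilde x,\tilde z)\leq C\e$. Hence $d(x,z)\leq d(y,z')+C\e$. Likewise $z$ has $k$-partners within $d(x,z)+C\e$ of $y$ and within $C\e$ of $z'$. This gives the opposite inequality.

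We now deduce $(*_{k+1})$. In this paragraph, partner means $(k+1)$-partner. Let $(z,y)\in S_{k+1}$ with $z\in B(x_0,R_{k+1})$. On a minimizing geodesic from $z$ to $x_0$, choose $o$ with $d(o,z)\leq3r_1$ and $B(o,r_1)\subset\Omega$. Let $x$ be another partner of $y$. For $u\in B(o,r_1)$ with partner $u'$, both $d(z,u)$ and $d(x,u)$ are within $C\e$ of $d(y,u')$. Lemma \ref{lem-coordinate} gives $d(x,z)\leq C\e$. Next, let $\tilde y$ be another partner of $z$, and let $o'$ be a partner of $o$, so that $d(y,o')\leq4r_1$. Every $u'\in B(o',r_1/2)$ has a partner $u$, and $d(u,o)\leq r_1/2+C\e$ shows that $u\in\Omega$. So $d(y,u')$ and $d(\tilde y,u')$ are within $C\e$ of $d(z,u)$. Lemma \ref{lem-coordinate} on $M_2$ gives $d(y,\tilde y)\leq C\e$.

For $k=k_*-1$ we have $\Omega=M_1$, which proves the proposition.
\end{proof}

\subsection{Construction of the diffeomorphism}

We pass from $S$ to a diffeomorphism by Cheeger's gluing argument \cite{Ch}.

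\begin{proposition}\label{prop-F}
There is a $C^1$ diffeomorphism $F:M_1\to M_2$ with $|F^*g_2-g_1|_{g_1}\leq C\e^{\alpha/2}$, such that $d(F(x),y)\leq C\e^{1/2}$ for all $(x,y)\in S$.
\end{proposition}

\begin{proof}
Let $r=\e^{1/2}$, and choose a map $\Psi:M_1\to M_2$ with graph in $S$. In the normalized charts at $x$ and $\Psi(x)$, (P1) and \eqref{distortion} give
$$\Psi(v)\cdot\Psi(v')=v\cdot v'+O(r^{2+\alpha})\quad\text{for }|v|,|v'|\leq30r.$$
Taking $v'=re_i$, we see that $\Psi$ is within $Cr^{1+\alpha}$ of an orthogonal map $F_x$ on this ball.

Call a $C^1$ map $G$ from an open subset of $M_1$ to $M_2$ \emph{good} if, for every $x$, in these charts,
$$|G-F_x|+r|dG-dF_x|\leq Cr^{1+\alpha}$$
on the part of $B(x,5r)$ where $G$ is defined. The restriction of $F_{x'}$ to $B(x',5r)$ is good. Indeed, if $d(x,x')<10r$, then $F_{x'}$ is within $Cr^{1+\alpha}$ of $F_x$ on all of $B(x,5r)$, and by (P2) its differential there is constant up to $O(r^\alpha)$. Also, let $G$ be good and let $0\leq\chi\leq1$ be a $C^1$ function supported in its domain, with $|d\chi|\leq C/r$. Then $\chi G+(1-\chi)F_x$, formed in the chart at $\Psi(x)$, is good on $B(x,2r)$, with a larger constant.

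Split a maximal $r$-separated set into $J\leq C$ classes, each $10r$-separated. Let $\varrho_j=(2-j/J)r$, and let $\Omega_j(\varrho)$ be the union of the balls of radius $\varrho$ about the points of the first $j$ classes. Given a good map $G$ on $\Omega_{j-1}(\varrho_{j-1})$, take $\chi$ as above, equal to $1$ on $\Omega_{j-1}(\varrho_j)$. Keep $G$ on the latter set, and use $\chi G+(1-\chi)F_x$ on $B(x,\varrho_j)$ for $x$ in the $j$-th class. This is a good map on $\Omega_j(\varrho_j)$. After $J$ steps we have a good map $F$ on $M_1$.

The two estimates follow from goodness. Moreover, $F$ is a local diffeomorphism that is injective on balls of radius $r$. If $F(x)=F(x')$, then $d(x,x')\leq Cr^{1+\alpha}$, so $x=x'$. As $M_1$ is compact and $M_2$ is connected, $F$ is onto.
\end{proof}

\section{Stability of the potential}\label{sec-potential}

We keep the setting of Section \ref{sec-metric}. For a function $f$ on $M_1$, write $f'=f\circ F^{-1}$.

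\begin{lemma}\label{lem-pullback}
For every Lipschitz function $f$ on $M_1$, we have $\|Wf-f'\|\leq C\e^c\|f\|_{C^{0,1}}$.
\end{lemma}

\begin{proof}
Let $K=K_{k_*}$. Take maximal $\e$-separated sets $\{x_i\}\subset M_1$ and $\{y_j\}\subset M_2$. Partition the manifolds into Borel sets $X_i\subset B(x_i,\e)$ and $Y_j\subset B(y_j,\e)$, and consider the blocks $\one_{Y_j}(Kf-f'K)\one_{X_i}$, where $f,f'$ act by multiplication.

If $(x_i,y_j)\in S$, subtracting the constant $f(x_i)$ from $f$ and $f'$ shows that the block has norm at most $C\e^{1/2}\|f\|_{C^{0,1}}$. By \eqref{distortion}, each index occurs in boundedly many such pairs. The other blocks, at most $C\e^{-2n}$ in number, have norm at most $2e^{-L^{1/4}}\|f\|_{L^\infty}$. Hence $\|Kf-f'K\|\leq C\e^{1/2}\|f\|_{C^{0,1}}$. By \eqref{W1} and $\sigma_{k_*}\leq L^{-1/4}$, we also have $\|Wu-Ku\|\leq C\e\|u\|_{H^1}$. Therefore
\begin{equation}\label{mult}
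\|W(fu)-f'\,Wu\|\leq C\e^{1/2}\|f\|_{C^{0,1}}\|u\|_{H^1}.
\end{equation}

Let $\phi=\phi_1^1$ and $\tilde\phi=\phi_1^2\circ F$. By (P3) and Definition \ref{def-data}, these functions are uniformly Lipschitz, bounded away from zero, and of the same sign. Take $u=\phi$ in \eqref{mult} and compare norms. Since $W$ is unitary, Proposition \ref{prop-F} gives
$$\Big|\int_{M_1}f^2\big(|\phi|^2-|\tilde\phi|^2\big)\Big|\leq C\e^{\alpha/2}\|f\|_{C^{0,1}}^2.$$
For $f=(1-d(x,\cdot)/r)_+$ this yields $|\phi(x)-\tilde\phi(x)|\leq C(r+\e^{\alpha/2}r^{-n-2})$. Choosing $r$ to be a small power of $\e$, we get $\|\phi-\tilde\phi\|_{L^\infty}\leq C\e^c$. Now apply \eqref{mult} to $f/\phi$ and $u=\phi$.
\end{proof}

\begin{proposition}\label{prop-q}
If the potentials are bounded in $C^{0,1}$, then $\|q_1-q_2\circ F\|_{L^\infty}\leq C\e^c$, for a smaller $c$.
\end{proposition}

\begin{proof}
Since $H_i1=q_i\in H^1$, the spectral theorem gives
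$$\big\|\sigma^{-1}(1-e^{-\sigma H_i}1)-q_i\big\|\leq C\sigma^{1/2}.$$
Lemma \ref{lem-pullback} gives $\|W1-1\|+\|Wq_1-q_1'\|\leq C\e^c$. With \eqref{W1}, for $L^{-1}\leq\sigma\leq1$,
$$\|q_1'-q_2\|\leq C\big(\sigma^{1/2}+\sigma^{-1}\e^c\big).$$
Take $\sigma=\e^{c/2}$. Since $q_1'-q_2$ is uniformly Lipschitz, its supremum is at most $C\|q_1'-q_2\|^{2/(n+2)}$.
\end{proof}

\section{Proofs of main results}

\begin{proof}[Proof of Theorem \ref{thm-stable}]
Combine Propositions \ref{prop-F} and \ref{prop-q} with \eqref{eps}. The exponents $C_1,\alpha,c$ depend only on $n,m$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-unique}]
Apply Lemma \ref{lem-sobolev} with $p=2$ in finitely many charts. For some $m,\Lambda$, both manifolds lie in $\M(n,m,\Lambda)$, and the hypotheses of Theorem \ref{thm-stable} hold for every small $\delta$, with the same $W$. Nothing else about the metrics is used below.

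The resulting maps $F_\delta$ are bi-Lipschitz, with constants tending to $1$. Along a sequence $\delta\to0$, they and their inverses converge uniformly to an isometry $F$ and its inverse. By \cite{Ta}, $F$ is a $C^1$ diffeomorphism. Lemma \ref{lem-pullback} gives $Wf=f\circ F^{-1}$ for Lipschitz $f$, and hence for all $f\in L^2$. Since $WH_1=H_2W$,
$$q_2=H_21=H_2W1=WH_11=q_1\circ F^{-1}.$$
This proves the theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-curv}]
We use the lower bound for the harmonic radius. Under either (a) or (b) with $n/2<p<\infty$, every point is the centre of a harmonic chart of uniform size in which the metric is uniformly elliptic and uniformly bounded in $W^{2,p}$. See \cite[Main Lemma 2.2, Remark 2.3]{A90} for (a) and \cite[Thm.~5.4]{Pe} for (b). If $p=\infty$, the same holds with every finite exponent, and we use $2n$.

For $s=2$, condition \eqref{range} reads $p>\max\{n/2,n-2\}$. By Lemma \ref{lem-sobolev}, the manifolds lie in a single class $\M(n,m,\Lambda)$, with $m$ depending only on $n,p$. Theorem \ref{thm-stable} applies.
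\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-uc}]
We may take $w$ real and the point to be the origin. After dividing by $\rho(0)$ and making a linear change in $x$, we have $\rho(0)=1$ and $a(0)=I$. We can also arrange that the normal pointing out of the side where $w$ vanishes is $(b,e_1)$. The hypersurface is timelike, so $|b|<1$. Fix $\kappa=\min\{1/10,1-b^2\}$.

After a sufficiently large dilation, \eqref{small} holds by Lemma \ref{lem-holder}, and $w=0$ on $\mathbb B\cap D_b$. Proposition \ref{prop-local} then applies to a multiple of $w$ for all large $\tau_0$. As $\tau_0\to\infty$ we have $G_\sigma(\chi w)\to\chi w$, so $w=0$ for $|z|<\eta^5$.
\end{proof}

\end{document}
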